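\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Eg}[Thm]{Example}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\P{\mathbb P}\def\D{\mathbb D}
\def\E{\mathbf E}\def\Pr{\mathbf P}
\def\sO{\mathcal O}\def\sF{\mathcal F}\def\sL{\mathcal L}
\def\sV{\mathcal V}\def\sZ{\mathcal Z}\def\sG{\mathcal G}
\def\Res{{\rm Res}}\def\dist{{\rm dist}}
\def\eps{\varepsilon}\def\ov{\overline}

\begin{document}
\title{Linear relations among characteristic exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the short relations among the multipliers of non-exceptional complex rational maps. Once $n^{O(1)}$ of the exponentially many cycles of period at most $n$ are removed, any $n$ of the remaining multipliers are multiplicatively independent, unless two of the cycles are matched by a periodic algebraic correspondence. Characteristic exponents are linearly independent over $\Q$ under the same condition, taken up to complex conjugation. Hence multiplicities in the length spectrum grow at most polynomially, and maps that are not intertwined up to complex conjugation share only polynomially many exponents. We also disprove the conjecture of Ji and Xie that the length spectrum determines the multiplier spectrum up to complex conjugation, and we prove a corrected form of it.
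\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $f:\P^1\to\P^1$ be a complex rational map of degree $d\geq2$. It has about $d^n/n$ cycles of period $n$, each with a multiplier. We ask which relations these numbers satisfy, and we show that the short relations have a geometric cause, with very few exceptions.

\subsection{Multipliers and characteristic exponents}
A periodic point $x$ of exact period $m$ has \emph{multiplier} $\rho(x)=df^m(x)$ and \emph{length} $|\rho(x)|$. If $\rho(x)\neq0$, its \emph{characteristic exponent} is $\chi(x)=m^{-1}\log|\rho(x)|$. These numbers depend only on the cycle. We name a cycle by any of its points, and a cycle always comes with its map.

Conjugating the coefficients of $f$ gives a map $\ov f$, of which $\ov x$ is a cycle with multiplier $\ov{\rho(x)}$. The \emph{multiplier spectrum} of $f$ is the sequence, indexed by $n$, of the multisets of multipliers at the fixed points of $f^n$. Their absolute values form the \emph{length spectrum}.

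\subsection{Exceptional maps and related cycles}
A map is \emph{exceptional} if it is a Latt\`es map or is conjugate to $z^{\pm d}$ or to $\pm T_d$, where $T_d$ is the Chebyshev polynomial. All exponents of such a map lie in $\Q\log d$. For other maps, relations arise in the following way.

\begin{Def}
Let $f,g$ be rational maps of degree at least $2$. An irreducible curve in $\P^1\times\P^1$ is \emph{special} if it dominates both factors and is preperiodic under $(f^a,g^b)$ for some $a,b\geq1$. The maps are \emph{intertwined} if a special curve exists. A cycle of $f$ and a cycle of $g$ are \emph{related} if they contain points $x$ and $y$ such that $(x,y)$ lies on a special curve.
\end{Def}

For instance, an automorphism of $f$ relates each cycle to its image, and $v$ relates the cycles of $u\circ v$ to those of $v\circ u$. Related cycles have multiplicatively dependent multipliers. For non-exceptional maps, each cycle is related to a bounded number of others (Lemma \ref{related}).

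\subsection{Statement of the main results}

\begin{Thm}\label{main}
Let $\sF$ be a finite set of non-exceptional complex rational maps of degree at least $2$. There is $A\geq1$ with the following property. For every $n\geq2$ there is a set $E_n$ of at most $n^A$ cycles of maps in $\sF$, containing the superattracting ones, such that for any $r\leq n$ cycles $x_1,\dots,x_r\notin E_n$ of maps in $\sF$, of period at most $n$:
\begin{enumerate}
\item $\rho(x_1),\dots,\rho(x_r)$ are multiplicatively dependent if and only if $x_i$ is related to $x_j$ for some $i\neq j$;
\item $\chi(x_1),\dots,\chi(x_r)$ are linearly dependent over $\Q$ if and only if $x_i$ is related to $x_j$ or to $\ov{x_j}$ for some $i\neq j$.
\end{enumerate}
\end{Thm}

The degrees of the maps may differ, the coefficients may be transcendental, and there is no hypothesis on the critical orbits. The coefficients of the relations are not restricted.

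\begin{Eg}
Let $f=z^2+c$ with $c\neq0,-2$. The special curves for $(f,f)$ are components of the curves $f^a(x)=f^b(y)$, and $f$ is intertwined with $\ov f$ only if $c$ is real; see \cite{MedSca} and \cite[\S1]{GNY}. So outside $E_n$, \emph{any} $n$ distinct cycles of period at most $n$ have independent multipliers. If $c\notin\R$, they also have independent exponents. If $c\in\R$, the relations among their exponents are generated by $\chi(\ov x)=\chi(x)$.
\end{Eg}

\begin{Rem}
Taking $n=\lfloor d^{m/(2A)}\rfloor$ shows that the theorem covers relations with exponentially many terms among the cycles of a large period $m$, outside a set of $d^{m/2}$ cycles.

If $\sF$ is defined over a finitely generated field $K$, then (1) holds for all cycles of period at most $n$ with more than $n^{A+1}$ conjugates over $K$. Indeed, one Galois automorphism moves $r\leq n$ such cycles out of $E_n$ at once.

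We do not know whether, for fixed $r$, a finite exceptional set suffices. We also do not know whether the bound on $r$ can be removed.
\end{Rem}

\subsection{Motivations and previous results}
\subsubsection{The question of Levy and Tucker}
Milnor conjectured that only exceptional maps have all their multipliers in the ring of integers of an imaginary quadratic field. Ji and Xie proved this \cite{JX23}, and Huguin \cite{Huguin} treated multipliers in any number field. Levy and Tucker asked whether the multipliers of a non-exceptional map generate a group of infinite rank. Ji, Xie and Zhang \cite{JXZ} showed that they do, and that even the exponents span an infinite-dimensional $\Q$-vector space. Zhang \cite{Zhang26b} has since extended the underlying criterion to finitely generated fields and to lengths of bounded degree.

These theorems produce some infinite independent family. Theorem \ref{main} tells which families are independent.

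\subsubsection{Spectral rigidity}
Outside the flexible Latt\`es locus, a map is determined up to finitely many conjugacy classes by its multiplier spectrum \cite{McMullen}, and even by its length spectrum \cite{JX23}. A general map is determined by its multiplier spectrum \cite{JX25}; see \cite{Zhang26a} for periods one and two. Two polynomials of the same degree over $\ov\Q$ with disconnected Julia sets have the same Lyapunov exponent exactly when they are intertwined up to complex conjugation \cite{JXZ26}. Theorem \ref{main} detects intertwining from single cycles.

\subsection{Sketch of the proofs}
Suppose for simplicity that the maps are defined over a number field, and let $\sigma$ be a random Galois automorphism. A relation among multipliers gives a linear relation among the random variables $\chi(\sigma x_j)$. Huguin \cite{Huguin} and Ji--Xie--Zhang \cite{JXZ} use equidistribution and a theorem of Zdunik to control the \emph{means} of such variables. We control their \emph{covariances}. The variances are at least $c/n$, the covariances of unrelated cycles are far smaller, and so no relation can hold.

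The covariance of two exponents is an average of covariances of $\log|df|(\sigma x)$ and $\log|dg|(\sigma y)$. In \S\ref{secequi} we show that such a covariance is polynomially small unless $(x,y)$ lies on a curve of polynomial degree. Over number fields, Yap \cite{Yap} proved a general theorem of this type. We give a direct proof for product test functions over finitely generated fields. It uses the energy inequality of Favre and Rivera-Letelier \cite{FRL}, and determinants as in \cite{Baker,BBW,DMN,Looper}.

We then have to count the preperiodic points on that curve. Finiteness is the dynamical Manin--Mumford theorem of Ghioca, Nguyen and Ye \cite{GNY}, and bounds uniform in the maps are given in \cite{MS,JY}. We need a bound polynomial in the degree of the curve, which we prove in \S\ref{seccurves}. The passage to unit scale used there goes back to Levin \cite{Levin}; see also \cite{DFG}.

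In \S\ref{secmain} we bound the variances from below. A cycle with a hidden symmetry is correlated with its own shifts, and we show that each such correlation increases the variance.

\subsection{Applications}
\subsubsection{Multiplicities and common exponents}

\begin{Cor}\label{mult}
Let $f$ be non-exceptional. There are $A$ and $C$ such that for all $n\geq2$, after removing at most $n^A$ cycles, each line $\Q t\subset\R$ contains the exponents of at most $C$ cycles of period at most $n$. In particular, the number of cycles of period at most $n$ with any one length is bounded by a polynomial in $n$.
\end{Cor}

For comparison, the length spectrum of a closed hyperbolic surface always has unbounded multiplicities \cite{Randol}.

\begin{Cor}\label{common}
Let $f,g$ be non-exceptional, with $f$ intertwined with neither $g$ nor $\ov g$. There is $A$ such that for all $n\geq2$, at most $n^A$ cycles $x$ of $f$ of period at most $n$ satisfy $\chi(x)\in\Q\,\chi(y)$ for a cycle $y$ of $g$ of period at most $n$.
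\end{Cor}

\subsubsection{Lengths versus multipliers}
Ji and Xie \cite[Conjecture 1.10]{JX25} conjectured that if two non-Latt\`es maps $f,g$ have the same length spectrum, then $g$ has the multiplier spectrum of $f$ or of $\ov f$. This is false.

\begin{Thm}\label{counter}
There are non-exceptional maps $f,g$ of degree $13$ with the same length spectrum, such that the multiplier spectrum of $g$ differs from those of $f$ and $\ov f$.
\end{Thm}

In the example some multipliers are preserved and the others are conjugated. Up to a polynomial error, nothing else can happen.

\begin{Cor}\label{corrected}
Let $f,g$ be non-exceptional of the same degree. There is $A$ such that for all $n\geq2$, any length-preserving bijection between the repelling fixed points of $f^n$ and those of $g^n$ preserves or conjugates the multiplier at all but $n^A$ points. If $f$ is not intertwined with $\ov f$, one of the two alternatives holds at all but $n^A$ points.
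\end{Cor}

\section{Random embeddings and potentials}\label{secprelim}
We write $[x,y]\leq1$ for the chordal distance and $B(x,r)$ for its balls. The Fubini--Study probability measure is $\omega$, and $|df|$ is the spherical norm of the differential. The \emph{degree} of a curve in $\P^1\times\P^1$ is the sum of the two degrees of its equation. Positive constants $C,c$ may change from line to line. They depend on the maps and on the ring $R$ below, but never on $\sigma$.

\subsection{Random embeddings}
Fix finitely many maps, and for each a homogeneous lift $F$ with $\Res(F)=1$. Let $R\subset\C$ be a finitely generated ring containing the coefficients of the lifts. Let $k\subset\C$ be the algebraic closure of its fraction field; all preperiodic points are defined over $k$. By Noether normalization, $R\otimes\Q$ is finite over a polynomial subring $\Q[t]=\Q[t_1,\dots,t_s]$. Let $\sO$ be the integral closure of $\Z[t]$ in $k$. Every element of $R$ has a nonzero integer multiple in $\sO$.

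Choose $\theta\in(S^1)^s$ according to Haar measure. Almost surely its coordinates are algebraically independent. Given a finite Galois extension of $\Q(t)$ in $k$, choose uniformly one of its embeddings $\sigma$ into $\C$ with $\sigma(t)=\theta$. These laws are compatible as the extension grows. All our random variables are Borel functions of the images of finitely many elements of $k$. So we speak of a \emph{random embedding} $\sigma$, and write $\Pr$ and $\E$ for probability and expectation. This is an elementary form of Moriwaki's construction \cite{Moriwaki}. We have
\begin{equation}\label{liouville}
\E\log|\sigma a|\geq0\qquad(0\neq a\in\sO),
\end{equation}
because the left side is a positive multiple of the logarithmic Mahler measure of the norm of $a$, a nonzero element of $\Z[t]$.

Each element of $R$ stays bounded as $\sigma$ varies. So the lifts $\sigma F$ stay in a compact subset of $\{\Res=1\}$. If $f$ is non-exceptional, so is the conjugate map $f^\sigma$. From now on, the analytic objects attached to $f$, such as $|df|$ and the measure $\mu$ below, are those of $f^\sigma$.

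\begin{Lem}\label{lift}
There is an integer $m_0\geq1$ such that every preperiodic point of $f$ has a lift $X\in k^2$ with finite $F$-orbit, and $m_0X\in\sO^2$ for every such lift.
\end{Lem}
\begin{proof}
Any lift satisfies $F^a(X)=cF^b(X)$ for some $a>b$, and rescaling $X$ makes $c=1$. As $\Res(F)=1$, we have $X_i^{2d-1}=P_{i0}F_0+P_{i1}F_1$ for forms $P_{ij}$ of degree $d-1$ over $R$. Choose $m_0$ so that the $m_0P_{ij}$ have coefficients in $\sO$.

Take a valuation of $k$ that is at most $1$ on $\sO$, and a vector $X$ of largest norm in a finite orbit. Then $\|X\|^{2d-1}\leq|m_0|^{-1}\|X\|^d$, so $\|m_0X\|\leq1$. Since $\sO$ is the intersection of the valuation rings containing it, the lemma follows.
\end{proof}

Preperiodic points will always be lifted in this way.

\subsection{Potentials}
Write $G(X)=\lim_j d^{-j}\log\|F^j(X)\|=\log\|X\|+\gamma(x)$. The measure of maximal entropy is $\mu=\mu_f=\omega+dd^c\gamma$. The functions $\gamma$ are bounded in a H\"older space $C^\alpha$, with $0<\alpha\leq1$, uniformly in $\sigma$. Hence $\mu(B(x,r))\leq Cr^\alpha$. Put
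$$\Theta(x,y)=-\log[x,y]+\gamma(x)+\gamma(y).$$
Since $\Res(F)=1$, we have (see \cite{DeMarco} and \cite[\S10.2]{BR})
\begin{equation}\label{meanzero}
\int\Theta(x,y)\,d\mu(y)=0\qquad\text{for all }x.
\end{equation}

For a form $s$ of degree $l$, put $|s|(x)=|s(X)|e^{-lG(X)}$. We use the same notation for forms in several variables. Our lifts of preperiodic points satisfy $G(\sigma X)=0$.

The next basis is the one used by Baker \cite{Baker}.

\begin{Lem}\label{basis}
Let $N=d^l$ with $l\geq1$. There are forms $s_1,\dots,s_N$ of degree $N-1$ over $R$ such that:
\begin{enumerate}
\item their determinant with respect to the monomials is $\pm1$;
\item $|\sigma s_i|\leq N^C$ on $\P^1$;
\item $m_0^{(d-1)l}s_i(X)\in\sO$ for the lift $X$ of any preperiodic point.
\end{enumerate}
\end{Lem}
\begin{proof}
Take the products $\prod_{j=0}^{l-1}M_j\circ F^j$, where each $M_j$ is a monomial of degree $d-1$. Then (2) holds because $\|F^j(X)\|\leq C$ when $G(X)=0$, and (3) follows from Lemma \ref{lift}.

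These products are independent for any $F$ with $\Res(F)\neq0$. Indeed, suppose that $\sum_MM\cdot(h_M\circ F)=0$, with forms $h_M$ of a common degree. For general $W\in\C^2$, the form $\sum_Mh_M(W)M$ of degree $d-1$ vanishes at $d$ distinct points of $\P^1$, so every $h_M$ is zero. Now use induction on $l$. The determinant is therefore a constant times a power of the irreducible polynomial $\Res(F)$. Taking $F=(X_0^d,X_1^d)$ shows that the constant is $\pm1$.
\end{proof}

\subsection{The variance of the derivative}
Let $\sL_f=\mu(\log|df|)$ and $\psi=\log|df|-\sL_f$. The signed measure $dd^c\psi$ has bounded total variation. So $(d^{-1}f_*)^j\psi$ has $\mu$-mean zero and is a potential of a signed measure of total variation $O(d^{-j})$. The functions $\Theta(\cdot,y)$ are bounded in $L^2(\mu)$. Hence, uniformly in $\sigma$,
\begin{equation}\label{decay}
\|(d^{-1}f_*)^j\psi\|_{L^2(\mu)}\leq Cd^{-j},\qquad|\mu(\psi\cdot\psi\circ f^j)|\leq Cd^{-j}.
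\end{equation}
Put $\sV_f=\mu(\psi^2)+2\sum_{j\geq1}\mu(\psi\cdot\psi\circ f^j)$. By Gordin's theorem \cite{Gordin}, the law of $(\log|df^l|-l\sL_f)/\sqrt l$ under $\mu$ tends to a centered Gaussian of variance $\sV_f$. Moreover $\sV_f=0$ only if $\psi$ is a coboundary in $L^2(\mu)$; see also \cite{PUZ}. Zdunik \cite{Zdunik} proved that this happens only for exceptional maps. Thus
\begin{equation}\label{zdunik}
\sV_f>0\quad\text{if $f$ is not exceptional.}
\end{equation}

\section{An equidistribution theorem}\label{secequi}
In this section $\Lambda\geq1$ and $0<\delta<1$. Test functions are real and may depend on $\sigma$. We begin with the inequality of Favre and Rivera-Letelier \cite{FRL}, in a form uniform in $\sigma$.

\begin{Lem}\label{energy}
For distinct points $x_1,\dots,x_N\in\P^1(\C)$, $N\geq2$, and a $\Lambda$-Lipschitz function $u$,
$$\sum_{i\neq j}\Theta(x_i,x_j)\geq\frac c{\Lambda^2}\Big(\sum_iu(x_i)-N\mu(u)\Big)^2-CN\log N.$$
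\end{Lem}
\begin{proof}
Let $\nu_i$ be the uniform probability measure on the circle of radius $r=N^{-1/\alpha}$ about $x_i$, and let $\nu=\sum\nu_i-N\mu$. By \eqref{meanzero},
$$\iint\Theta\,d\nu\,d\nu=\sum_{i,j}\iint\Theta\,d\nu_i\,d\nu_j.$$
As $\nu$ has mass zero, the left side is a fixed multiple of the Dirichlet energy of a potential of $\nu$. By Cauchy--Schwarz it is at least $c\,\nu(u)^2/\Lambda^2$.

The function $-\log[x,\cdot]$ is superharmonic up to a smooth term, and $\gamma$ is H\"older. So the terms with $i\neq j$ are at most $\Theta(x_i,x_j)+Cr^\alpha$. Those with $i=j$ are at most $C\log N$. Finally, $\nu(u)$ differs from $\sum u(x_i)-N\mu(u)$ by at most $\Lambda Nr\leq\Lambda$.
\end{proof}

\begin{Prop}\label{equi1}
Let $u$ be $\Lambda$-Lipschitz. All but at most $(C\Lambda/\delta)^3$ preperiodic points $x$ of $f$ satisfy $|\E[u(\sigma x)-\mu(u)]|\leq\delta$.
\end{Prop}
\begin{proof}
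Suppose that $N=d^l$ points $x_i$ violate the inequality with the same sign. By Lemma \ref{basis}, the determinant $\Delta=\det(s_i(X_j))$ equals $\pm\prod_{i<j}X_i\wedge X_j\neq0$, and $m_0^{(d-1)lN}\Delta\in\sO$. So \eqref{liouville} gives
$$\E\sum_{i\neq j}\Theta(\sigma x_i,\sigma x_j)=-2\,\E\log|\sigma\Delta|\leq CN\log N.$$
By Lemma \ref{energy}, $(N\delta)^2\leq C\Lambda^2N\log N$, which bounds $N$.
\end{proof}

A point $(x,y)$ is \emph{preperiodic} if $x$ is preperiodic for $f$ and $y$ is preperiodic for $g$.

\begin{Prop}\label{equi2}
Let $u,v$ be $\Lambda$-Lipschitz with $|u|,|v|\leq1$. There is a curve of degree at most $(C\Lambda/\delta)^5$ containing every preperiodic point $(x,y)$ with
$$\big|\E[u(\sigma x)v(\sigma y)-\mu_f(u)\mu_g(v)]\big|>\delta.$$
\end{Prop}
\begin{proof}
Split $u$ and $v$ into positive and negative parts, and use the identity $-uv=(1-u)v+(1-v)-1$. We may then assume that $0\leq u,v\leq1$, and consider only the set $S$ of preperiodic points where the expectation exceeds $\delta$.

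Let $D\geq2$ and $\tau=\sqrt D$. Choose powers $N_1$ of $\deg f$ and $N_2$ of $\deg g$ in $[D,CD]$. Let $(s_i)$ and $(s'_j)$ be the corresponding bases from Lemma \ref{basis}.

Fix $\sigma$. On complex forms of degree $N_1-1$ consider the two Hermitian norms
$$\|s\|_\epsilon^2=\int|s|^2e^{2\epsilon\tau u}\,\omega\qquad(\epsilon=0,1).$$
The logarithms of the weights oscillate by $O(1)$ on discs of radius $(D\Lambda)^{-1/\alpha}$. The sub-mean value inequality therefore gives
\begin{equation}\label{submean}
|s|(x)\,e^{\epsilon\tau u(x)}\leq(D\Lambda)^C\|s\|_\epsilon.
\end{equation}
Choose a basis $(h_i)$ that is orthonormal for $\|\cdot\|_0$ and orthogonal for $\|\cdot\|_1$. Write $\|h_i\|_1=e^{\tau a_i}$, with $0\leq a_i\leq1$. Then
\begin{equation}\label{local}
|h_i|(x)\leq(D\Lambda)^C\exp\big(-\tau(u(x)-a_i)^+\big).
\end{equation}

Let $\sG_\epsilon$ be the Gram determinant of $(\sigma s_i)$ for $\|\cdot\|_\epsilon$. Then $\sG_1/\sG_0=\exp(2\tau\sum a_i)$. By Lemma \ref{basis}(1) and Andr\'eief's identity,
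$$\sG_\epsilon=\frac1{N_1!}\int\exp\Big(-\sum_{i\neq j}\Theta(x_i,x_j)+2\epsilon\tau\sum_iu(x_i)\Big)\,\omega^{\otimes N_1}.$$
Lemma \ref{energy} gives
$$\log\sG_0\leq CN_1\log D,\qquad\log\sG_1\leq2\tau N_1\mu_f(u)+C\tau^2\Lambda^2+CN_1\log D.$$
For $\epsilon=0$ the integrand is somewhere at least $1$, by \eqref{meanzero}. Applying \eqref{submean} in each variable, we get $\log\sG_0\geq-CN_1\log(D\Lambda)$. So the average $\ov a$ of the $a_i$ satisfies
$$\ov a\leq\mu_f(u)+C\eta,\qquad\text{where }\eta=(\Lambda^2+\log D)/\sqrt D.$$
In the same way, $g$ and $v$ give a basis $(h'_j)$ and numbers $b_j\in[0,1]$ with average $\ov b\leq\mu_g(v)+C\eta$.

Suppose that no nonzero form of bidegree $(N_1-1,N_2-1)$ vanishes on $S$. Then there are $N=N_1N_2$ points $(x_l,y_l)\in S$ with
$$\Delta=\det\big(s_i(X_l)s'_j(Y_l)\big)_{(i,j),\,l}\neq0.$$
As before, $\E\log|\sigma\Delta|\geq-CN\log D$.

To bound $|\sigma\Delta|$ from above, pass to the basis $(h_ih'_j)$. By the upper bound on $\sG_0$ and its analogue for $g$, this costs a factor of at most $D^{CN}$. Expand the new determinant, and apply \eqref{local} together with
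$$(u-a)^++(v-b)^+\geq uv-ab\qquad(u,v,a,b\in[0,1]).$$
In each term of the expansion, every pair $(i,j)$ and every $l$ occurs once. Hence
$$\log|\sigma\Delta|\leq CN\log(D\Lambda)-\tau\Big(\sum_lu(\sigma x_l)v(\sigma y_l)-N\,\ov a\,\ov b\Big).$$
Since $\ov a\,\ov b\leq\mu_f(u)\mu_g(v)+C\eta$, taking expectations gives $\delta\leq C\eta$. This fails for $D=(C'\Lambda/\delta)^5$ with $C'$ large.
\end{proof}

\section{Preperiodic points on curves}\label{seccurves}
Let $f,g$ have degrees $d_f,d_g\geq2$, with $f$ non-exceptional. We use the following theorem.

\begin{Thm}[{\cite[Theorem 1.1]{GNY}}]\label{gny}
An irreducible complex curve dominating both factors of $\P^1\times\P^1$ contains infinitely many preperiodic points if and only if it is special. In that case it is preperiodic under some $(f^a,g^b)$ with $d_f^a=d_g^b$.
\end{Thm}

Our goal in this section is the following statement.

\begin{Prop}\label{mm}
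There are $A\geq2$ and a finite set $\sZ$ of special curves with the following property. Let $\Gamma$ be an irreducible curve of degree $D$ dominating both factors. If $\Gamma$ contains more than $D^A$ preperiodic points, then $(f^a,g^b)(\Gamma)\in\sZ$ for some $0\leq a,b\leq A\log D$. In particular, $\Gamma$ is special.
\end{Prop}

\subsection{Inverse branches}
Let $\Sigma\subset\P^1$ be finite and $0<r<1/2$. Call $x$ \emph{$(a,r,\Sigma)$-regular} for $f$ if $f^a$ has an inverse branch on $B(f^a(x),r)$ that sends $f^a(x)$ to $x$ and whose image avoids $\Sigma$. The count in the next proof is that of Lyubich \cite{Lyubich}.

\begin{Lem}\label{regular}
Given $\eps>0$ and $C_0$, there are $r>0$ and $C$ with the following property. If $\Sigma\subset\P^1(k)$ has at most $C_0d_f^a$ elements, then all but $C^{a+1}$ preperiodic points $x$ satisfy
$$\Pr\big(\sigma x\text{ is not }(a,r,\sigma\Sigma)\text{-regular}\big)\leq\eps.$$
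\end{Lem}
\begin{proof}
Fix $\sigma$. A component of $f^{-a}(B(w,2r))$ of degree $e\geq2$ contains at least $e-1\geq e/2$ critical points of $f^a$, counted with multiplicity. So the number of preimages of $w$ that are not $(a,2r,\sigma\Sigma)$-regular is at most twice the number of critical points and points of $\sigma\Sigma$ that $f^a$ maps into $B(w,2r)$. Integrate over $w$ and use $(f^a)^*\mu=d_f^a\mu$. We find that the set $U$ of $(a,2r,\sigma\Sigma)$-regular points has $\mu(U)\geq1-Cr^\alpha$.

Let $C_1\geq1$ be a uniform Lipschitz constant for $f$. Every point at distance less than $rC_1^{-a}$ from $U$ is $(a,r,\sigma\Sigma)$-regular. Choose $r$ with $Cr^\alpha\leq\eps/2$, and apply Proposition \ref{equi1} to $\min\{1,r^{-1}C_1^a\dist(\cdot,U)\}$.
\end{proof}

The lemma also holds for $g$, since it does not use that $f$ is non-exceptional.

\subsection{Comparing the two expansions}
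Let $\Gamma$ be an irreducible curve over $k$ whose projections $\pi_1,\pi_2$ have degrees $p,q\geq1$. Its equation has degree $q$ in $x$ and $p$ in $y$, and its degree is $D=p+q$. Let $W\subset\Gamma$ consist of the singular points, the critical points of the projections, and the points with a coordinate in $\{0,1,\infty\}$. By B\'ezout's theorem, $\#W\leq CD^2$.

Call $(a,b)$ \emph{matched} if
$$|\log(p\,d_f^a)-\log(q\,d_g^b)|\leq\log(d_fd_g).$$
For $z=(x,y)\in\Gamma\setminus W$, with $x$ not critical for $f^a$ and $y$ not critical for $g^b$, put
$$J_{a,b}(z)=\frac{|d(f^a\circ\pi_1)(\xi)|}{|d(g^b\circ\pi_2)(\xi)|},\qquad0\neq\xi\in T_z\Gamma.$$
We compute $J_{a,b}(\sigma z)$ on the conjugate curve, with the conjugate maps.

\begin{Lem}\label{balance}
For every $\eps>0$ there is $M\geq1$, independent of $\Gamma$, with the following property. If $(a,b)$ is matched and $d_f^a,d_g^b\geq MD^2$, then all but $(d_f^ad_g^b)^M$ preperiodic points $z\in\Gamma$ satisfy
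$$\Pr\big(M^{-1}\leq J_{a,b}(\sigma z)\leq M\big)\geq1-2\eps.$$
\end{Lem}
\begin{proof}
The argument is symmetric in $f$ and $g$, so it suffices to treat the upper bound, with probability $1-\eps$. We choose in turn $r$, $M_1$, an integer $j$, and $M\geq d_f^j$, all depending only on $\eps$. Put $a'=a-j$ and $B=d_g^b$. Then $d_f^{a'}\geq D^2$ and $B\geq D^2$.

Say that $z=(x,y)$ is \emph{good for $\sigma$} if $\sigma x$ is $(a',r,\sigma\pi_1(W))$-regular for $f$ and $\sigma y$ is $(b,r,\sigma\pi_2(W))$-regular for $g$. Choose $r$ by Lemma \ref{regular}. After discarding $(d_f^ad_g^b)^C$ points, every preperiodic $z\in\Gamma$ has $J_{a,b}(z)$ defined and is good with probability at least $1-\eps/4$.

Put $N=qB^2$. Suppose that more than $N+pq$ of the remaining points satisfy $\Pr(J_{a,b}(\sigma z)>M)>\eps$. A nonzero form of bidegree $(q-1,B^2-1)$ does not vanish on $\Gamma$, so it has at most $N+pq$ zeros there. As a basis of these forms, take the products of the monomials in $x$ with the basis of Lemma \ref{basis} in $y$. We can then find $z_1,\dots,z_N$ among our points at which the evaluation determinant $\Delta$ is nonzero. Since $q\leq B$, Lemmas \ref{lift} and \ref{basis} and \eqref{liouville} give
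\begin{equation}\label{twobounds}
\E\log|\sigma\Delta|\geq-CNB,\qquad\sup\log|\sigma\Delta|\leq CNB.
\end{equation}
Here the supremum is that of the norm of the determinant over all $N$-tuples of complex points.

Fix $\sigma$ and omit it from the notation. For a good point $z_i$, the two inverse branches lift to $\Gamma$. They give injective holomorphic discs $\alpha_i,\beta_i:\D\to\Gamma\setminus W$ centered at $z_i$. We parametrize them so that $f^{a'}\pi_1\alpha_i$ and $g^b\pi_2\beta_i$ are, up to rotations of the sphere, the same linear map of $\D$ onto a ball of radius $r$. Write $\D_t=\{|\zeta|<t\}$.

\smallskip
\emph{Step 1: few discs $\beta_i$ are crowded.}
Let $I_0$ be the set of good indices $i$ such that $\beta_i(\D_{1/4})$ contains at least $M_1B$ of the other points $z_l$.

The map $\pi_1\beta_i$ omits $0,1,\infty$. By Montel's theorem, its spherical derivative on $\D_{1/2}$ is bounded by an absolute constant. The same is true of $g^b\pi_2\beta_i$, and
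$$(\pi_2\beta_i)^*\mu_g=B^{-1}(g^b\pi_2\beta_i)^*\mu_g.$$
So the measure $(q-1)(\pi_1\beta_i)^*\mu_f+(B^2-1)(\pi_2\beta_i)^*\mu_g$ has a potential bounded by $CB$ on $\D_{1/2}$. If a form $s$ of bidegree $(q-1,B^2-1)$ has at least $n$ zeros in $\beta_i(\D_{1/4})$, Jensen's formula therefore gives
\begin{equation}\label{jensen}
\log|s|(z_i)\leq\max_{|\zeta|=1/2}\log|s|(\beta_i(\zeta))-n\log2+CB.
\end{equation}

For $I\subset I_0$ and $i\in I$, let $n_i$ count the indices $l\notin I$ with $z_l\in\beta_i(\D_{1/4})$. Averaging over all subsets of $I_0$ shows that some $I$ has $\sum_{i\in I}n_i\geq M_1B\,\#I_0/4$. As a function of its $i$-th point, the determinant vanishes at each $z_l$ with $l\notin I$. Apply \eqref{jensen} to the variables $i\in I$ one after another, each time moving the point to where the maximum is attained. With \eqref{twobounds} we obtain
$$\log|\sigma\Delta|\leq CNB-\Big(\frac{M_1\log2}4-C\Big)B\,\#I_0.$$
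Take expectations. For $M_1$ large enough, $\E\,\#I_0\leq\eps N/4$.

\smallskip
\emph{Step 2: most discs $\alpha_i$ are crowded.}
Partition $\P^1$ into $C_r$ sets $Q$ of diameter at most $r/4$, and pick a point $w_Q$ in each. Label a good index $i$ by the set $Q$ containing $f^{a'}(x_i)$ and by the point of $\alpha_i(\D)$ above $w_Q$. There are at most $C_r\,p\,d_f^{a'}$ labels. If $i$ and $l$ have the same label, their inverse branches agree on the intersection of their balls, which is connected. So $z_l\in\alpha_i(\D_{1/2})$.

Hence, for all but $\eps N/4$ good indices $i$, the disc $\alpha_i(\D_{1/2})$ contains at least
$$\frac{\eps N}{4C_r\,p\,d_f^{a'}}-1\geq\frac{c\,\eps}{C_r}\,d_f^jB-1$$
other points. Here we used that $(a,b)$ is matched. Choose $j$ so that this number is at least $M_1B$.

\smallskip
\emph{Step 3: conclusion.}
Let $i$ be an index as in Step 2, with $J_{a',b}(z_i)\geq32$. Then $|\alpha_i'(0)|\leq|\beta_i'(0)|/32$. Lift both discs to the universal cover of $\Gamma\setminus W$, which is a disc. Koebe's growth and one-quarter theorems give $\alpha_i(\D_{1/2})\subset\beta_i(\D_{1/4})$, so $i\in I_0$.

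Thus the expected number of indices with $J_{a',b}(\sigma z_i)\geq32$ is at most $3\eps N/4$. Now $J_{a,b}\leq C_1^jJ_{a',b}$, where $C_1$ bounds $|df|$. For $M\geq32C_1^j$ this contradicts the choice of the $z_i$.
\end{proof}

\subsection{Proof of Proposition \ref{mm}}
Let $M$ be given by Lemma \ref{balance} for $\eps=1/40$. For $t_0>0$, the central limit theorem and dominated convergence give
$$\E\Big|\mu_f\Big(\exp\big(it_0l^{-1/2}\log|df^l|\big)\Big)\Big|\longrightarrow\E\,e^{-t_0^2\sV_f/2}\qquad(l\to\infty).$$
By \eqref{zdunik}, the limit is less than $1/10$ for large $t_0$. So we can fix $l$, then $t=t_0/\sqrt l$, and then $T$, such that $2t\log M\leq1/4$ and
$$\E|\mu_f(e^{itU})|<1/10,\qquad\text{where }U=\max\{\log|df^l|,-T\}.$$
Fix $l'\geq0$ with $|l\log d_f-l'\log d_g|\leq\frac12\log d_g$, and put $V=\max\{\log|dg^{l'}|,-T\}$. The functions $U,V$ are uniformly Lipschitz. Apply Proposition \ref{equi2} to $\cos(tU)\cos(tV)$ and to $\sin(tU)\sin(tV)$. We get a curve $H$, depending only on $f$ and $g$, that contains every preperiodic $(x',y')$ with
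\begin{equation}\label{cosine}
\E\cos\big(tU(\sigma x')-tV(\sigma y')\big)\geq1/2.
\end{equation}
Let $\sZ$ be the set of special components of $H$.

Now let $\Gamma$ be as in the statement. It is the only curve of its bidegree through its preperiodic points, so it is defined over $k$. Choose $a,b=O(\log D)$ with $d_f^a,d_g^b\geq MD^2$ and $|\log(p\,d_f^a)-\log(q\,d_g^b)|\leq\frac12\log d_g$. Both $(a,b)$ and $(a+l,b+l')$ are matched. For $z=(x,y)$ put $(x',y')=(f^a(x),g^b(y))$. Then
$$\frac{J_{a+l,b+l'}(z)}{J_{a,b}(z)}=\frac{|df^l(x')|}{|dg^{l'}(y')|}.$$
By Lemma \ref{balance}, all but $D^C$ preperiodic $z\in\Gamma$ satisfy $|U(\sigma x')-V(\sigma y')|\leq2\log M$ with probability at least $9/10$. For these points \eqref{cosine} holds, so $(x',y')\in H$.

The map $(f^a,g^b)$ and the curve $\Gamma'=(f^a,g^b)(\Gamma)$ have degree at most $D^C$. If $A$ is large, B\'ezout's theorem shows that $\Gamma'$ is a component of $H$. By Theorem \ref{gny}, the non-special components of $H$ that dominate both factors contain finitely many preperiodic points. For large $A$, the curve $\Gamma'$ contains more than these, so $\Gamma'\in\sZ$. Then $\Gamma$ has infinitely many preperiodic points, and it is special. \qed

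\subsection{Related cycles}
By Theorem \ref{gny}, all members of $\sZ$ are preperiodic under one map $\Phi=(f^a,g^b)$. If $d_f=d_g$, we take $a=b=1$. Let $Z(f,g)$ be the union of the periodic curves in their orbits; it is empty if $\sZ$ is. When $f=g$, we add to it the diagonal and the graph of $f$. Then $\Phi(Z(f,g))=Z(f,g)$, and every periodic point on a member of $\sZ$ lies on $Z(f,g)$.

Special curves have infinitely many preperiodic points, so Proposition \ref{mm} applies to them. Thus two cycles are related if and only if they contain points $x,y$ with $(x,y)\in Z(f,g)$.

\begin{Lem}\label{related}
\begin{enumerate}
\item Each cycle of $f$ is related to at most $C$ cycles of $g$.
\item If $x$ and $y$ are related, then $\rho(x)^i=\rho(y)^j$ for some $i,j\geq1$.
\item Suppose that $d_f=d_g$. Outside a finite set of cycles, related cycles $x,y$ satisfy $df^n(x)=dg^n(y)$ whenever $f^n(x)=x$ and $g^n(y)=y$.
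\end{enumerate}
\end{Lem}
\begin{proof}
Write $Z=Z(f,g)$. By $\Phi$-invariance, every cycle related to $x$ has a point $y$ with $(f^i(x),y)\in Z$ for some $0\leq i<a$. This gives (1).

Let $(x,y)\in Z$ be periodic. Some iterate $\Phi^n$ fixes this point and a local branch of $Z$ through it. Let $\rho$ be the multiplier of $\Phi^n$ on the normalization of that branch, and let $e_1,e_2$ be the local degrees of the projections. Then $df^{an}(x)=\rho^{e_1}$ and $dg^{bn}(y)=\rho^{e_2}$, which gives (2). At all but finitely many points of $Z$ there is only one branch and $e_1=e_2=1$. This gives (3).
\end{proof}

\section{Proof of Theorem \ref{main}}\label{secmain}
The ``if'' statements follow from Lemma \ref{related}(2). For the converses, we may assume that $n$ is large, since for bounded $n$ we can put all cycles of period at most $n$ in $E_n$.

\subsection{Truncation}
For $f\in\sF$, let $P_f$ be the reduced equation of $Z(f,f)$. It has degree at least $2$ in each variable, and its discriminants with respect to the two variables are nonzero binary forms. Choose $R$ to contain the coefficients of the lifts, those of the $P_f$, and the inverse of one nonzero coefficient of each discriminant. Let $p$ bound the degrees of the curves $Z(f,f)$.

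Let $\Sigma_f$ consist of the critical points of $f$ and the roots of its two discriminants. Put
$$w(x)=\log\big(2/\dist(x,\sigma\Sigma_f)\big).$$
Then $\mu\{w>t\}\leq Ce^{-\alpha t}$, and $\big|\log|df|\big|\leq C_2w$ for a constant $C_2$.

Let $z=(x,y)$ lie on the conjugate of $Z(f,f)$, with $x,y\notin\sigma\Sigma_f$. It is a smooth point. Let $h(z)=\log(|d\pi_2(\xi)|/|d\pi_1(\xi)|)$ for a nonzero tangent vector $\xi$. In unitary coordinates centered at $x$ and $y$, this ratio is the quotient of the absolute values of the two partial derivatives of $\sigma P_f$. Both are bounded above. Each is bounded below by a constant times the absolute value of a discriminant, because the discriminant of a bounded binary form is $O(1)$ times its derivative at any root. By the choice of $R$,
\begin{equation}\label{slope}
|h(z)|\leq C\big(w(x)+w(y)\big).
\end{equation}
Since the curve is invariant, whenever both values of $h$ are defined we have
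\begin{equation}\label{cocycle}
\log|df(y)|-\log|df(x)|=h(f(x),f(y))-h(x,y).
\end{equation}

Put $T=C_3\log n$ and
$$\ell_f=\max\{\log|df|,-C_2T\},\qquad\lambda_f=\mu_f(\ell_f),\qquad\varphi_f=\ell_f-\lambda_f.$$
Choose the constant $C_3$ so large that $\mu\{w>T-1\}\leq n^{-11}$ and $\|\ell_f-\log|df|\|_{L^2(\mu)}\leq1/n$. Then $\varphi_f$ is $n^C$-Lipschitz, and $\varphi_f$ and $\lambda_f$ are $O(\log n)$. Also $\ell_f=\log|df|$ where $w\leq T$.

With $\psi$ as in \eqref{decay}, put $c_j=\E\,\mu(\psi\cdot\psi\circ f^{|j|})$. By \eqref{decay} and \eqref{zdunik},
\begin{equation}\label{cj}
|c_j|\leq Cd^{-|j|},\qquad\ov\sV:=\sum_{j\in\Z}c_j=\E\,\sV_f>0.
\end{equation}

\subsection{The exceptional set}

\begin{Lem}\label{exceptional}
There are an integer $L$ with $\log n\leq L\leq C\log n$, and a set $E$ of at most $n^C$ cycles, with the following properties. Let $f,g\in\sF$, and let $x,y$ be periodic points of $f,g$ whose cycles are not in $E$. Then:
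\begin{enumerate}
\item[(a)] $\Pr(w(\sigma x)>T)\leq n^{-10}$ and $\E\min\{w(\sigma x),T\}^2\leq C$;
\item[(b)] $|\E[\varphi_f(\sigma x)\lambda_g]|\leq n^{-10}$;
\item[(c)] $|\E[\varphi_f(\sigma x)\varphi_g(\sigma y)]|\leq n^{-10}$, unless $(f^a(x),g^b(y))\in Z(f,g)$ for some $0\leq a,b\leq L$;
\item[(d)] the period of $x$ exceeds $6pL$, and for $0\leq j\leq6pL$,
$$\big|\E[\varphi_f(\sigma x)\varphi_f(\sigma f^j(x))]-c_j\big|\leq C/n.$$
\end{enumerate}
\end{Lem}
\begin{proof}
By Proposition \ref{equi2}, the periodic pairs that violate the inequality in (c) lie on a curve $H$ of degree at most $n^C$. Put in $E$ the cycles through the constant coordinate of a vertical or horizontal component of $H$. Among the other components, the non-special ones contain at most $n^C$ preperiodic points in total, by Proposition \ref{mm}. Put in $E$ the cycles through their coordinates. The remaining pairs lie on special components. Proposition \ref{mm} then gives (c), with $L=O(\log n)$.

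For (a), (b) and (d), apply Proposition \ref{equi1} to
$$\min\{1,(w-T+1)^+\},\qquad\min\{w,T\}^2,\qquad\lambda_g\varphi_f,\qquad\varphi_f\cdot\varphi_f\circ f^j.$$
These are $O(\log n)$ functions, all $n^C$-Lipschitz. Put in $E$ the cycles through the resulting exceptional points, and the at most $n^C$ cycles of period at most $6pL$.
\end{proof}

By (a), the set $E$ contains the superattracting cycles. For a cycle $x\notin E$ of $f$, of period $m\leq n$, define
$$\xi_x=\frac1m\sum_{i=0}^{m-1}\varphi_f(\sigma f^i(x)).$$
Let $\Omega_x$ be the event that $w\leq T$ at all points of $\sigma x$. Then $\Pr(\Omega_x)\geq1-n^{-9}$, and
\begin{equation}\label{trunc}
m^{-1}\log|\sigma\rho(x)|=\xi_x+\lambda_f\qquad\text{on }\Omega_x.
\end{equation}

\subsection{A lower bound for the variance}

\begin{Lem}\label{variance}
If $x\notin E$ has period $m\leq n$, then $\E\,\xi_x^2\geq c/n$.
\end{Lem}
\begin{proof}
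Choose the base point $x$ uniformly in its cycle, independently of $\sigma$, and include this choice in $\E$. The sequence $\varphi_j=\varphi_f(\sigma f^j(x))$, $j\in\Z/m$, is then stationary. Put $\kappa_j=\E[\varphi_0\varphi_j]$, so that $m\,\E\,\xi_x^2=\sum_{j\in\Z/m}\kappa_j$.

Let $J=\{j\in\Z/m:(x,f^j(x))\in Z(f,f)\}$. By invariance, $J$ does not depend on the base point. It contains $0$ and has at most $p$ elements. By (c), $|\kappa_j|\leq n^{-10}$ when $j$ is at distance more than $L$ from $J$.

The $2L$-neighborhood of $J$ is a disjoint union of at least one and at most $p$ arcs. Each has the form $j_0+I$, where $j_0\in J$ and $I\supset[-2L,2L]$ is an interval of at most $5pL$ integers.

Let $K$ be a large integer, independent of $n$, and put $S=\varphi_0+\dots+\varphi_{K-1}$. Below, $o(1)$ refers to $n\to\infty$ with $K$ fixed, and $C$ does not depend on $K$. We have
$$K\sum_{j\in\Z/m}\kappa_j=\sum_{j\in\Z/m}\E[S\varphi_j].$$
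The indices outside the arcs contribute $o(1)$.

Consider an arc $j_0+I$. By (d) and \eqref{cj},
$$\E\Big[S\sum_{j\in I}\varphi_j\Big]=K\ov\sV+o(1),\qquad\E S^2\leq CK+o(1).$$
The points $z_j=\sigma(f^j(x),f^{j_0+j}(x))$ lie on the conjugate of $Z(f,f)$. On $\Omega_x$, identity \eqref{cocycle} gives
$$\sum_{j\in I}(\varphi_{j_0+j}-\varphi_j)=h(z_{\max I+1})-h(z_{\min I}).$$
By \eqref{slope} and (a), the right side has $L^2$-norm at most $C$ on $\Omega_x$. The left side and $S$ are always $O(\log^2n)$, so the complement of $\Omega_x$ contributes $o(1)$. By Cauchy--Schwarz,
$$\E\Big[S\sum_{j\in I}\varphi_{j_0+j}\Big]\geq K\ov\sV-C\sqrt K-o(1).$$
Fix $K$ with $C\sqrt K\leq K\ov\sV/3$. For large $n$, every arc contributes at least $K\ov\sV/2$. Hence $m\,\E\,\xi_x^2\geq\ov\sV/3$.
\end{proof}

\subsection{End of the proof}
We prove (1) with $E_n=E$. Let $x_1,\dots,x_r\notin E$ be pairwise unrelated cycles of maps $f_1,\dots,f_r\in\sF$. Let their periods be $m_j\leq n$, and let $r\leq n$. Suppose that their multipliers satisfy a nontrivial multiplicative relation. Applying $\sigma$ to it, and renumbering, we get
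$$\sum_jq_j\,m_j^{-1}\log|\sigma\rho(x_j)|=0\quad\text{for all }\sigma,\qquad q_1=1,\quad|q_j|\leq1.$$
Put $Y=\sum_jq_j(\xi_{x_j}+\lambda_{f_j})$. By \eqref{trunc}, $Y$ vanishes outside an event of probability at most $n^{-8}$. Also $Y=O(n\log n)$ and $\xi_{x_1}=O(\log n)$. Hence $|\E[\xi_{x_1}Y]|\leq n^{-6}$.

On the other hand, (b) gives $|\E[\xi_{x_1}\lambda_{f_j}]|\leq n^{-10}$ for all $j$. As the cycles are unrelated, (c) gives $|\E[\xi_{x_1}\xi_{x_j}]|\leq n^{-10}$ for $j\geq2$. By Lemma \ref{variance},
$$\E[\xi_{x_1}Y]\geq c/n-2n^{-9}.$$
This is a contradiction for large $n$, and (1) follows.

For (2), apply (1) to $\sF\cup\ov\sF$, with $2n$ in place of $n$. Enlarge the exceptional set by the finite sets of Lemma \ref{related}(3) for the pairs $(f,\ov f)$, and then by complex conjugates. Suppose that $x_i$ is related to neither $x_j$ nor $\ov{x_j}$ for $i\neq j$. As in \cite{JXZ}, a nontrivial linear relation among the exponents gives
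$$\prod_j\big(\rho(x_j)\rho(\ov{x_j})\big)^{a_j}=1,$$
with integers $a_j$ that are not all zero. If $x_j$ is related to $\ov{x_j}$, then $\rho(\ov{x_j})=\rho(x_j)$ by Lemma \ref{related}(3), and we replace $\rho(\ov{x_j})$ by $\rho(x_j)$. We are left with a nontrivial relation among at most $2n$ pairwise unrelated cycles. This contradicts (1). \qed

\section{Proofs of the applications}

\subsection{Proofs of Corollaries \ref{mult}, \ref{common} and \ref{corrected}}
Apply Theorem \ref{main}(2) with $\sF=\{f\}$ or $\{f,g\}$, and with $r\leq2$. All cycles below have period at most $n$.

Two cycles outside $E_n$ whose exponents lie on the same line $\Q t$ are related up to complex conjugation. By Lemma \ref{related}(1), each line therefore contains the exponents of at most $C$ such cycles. This proves Corollary \ref{mult}.

In Corollary \ref{common}, no cycle of $f$ is related to a cycle of $g$ or $\ov g$. So if $\chi(x)\in\Q\,\chi(y)$ and $x\notin E_n$, then $y\in E_n$. By the previous paragraph, each such $y$ accounts for at most $C$ cycles $x\notin E_n$. This proves Corollary \ref{common}.

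For Corollary \ref{corrected}, discard the pairs of the bijection that involve a cycle in $E_n$, or in the finite sets coming from Lemma \ref{related}(3) for $(f,g)$ and $(f,\ov g)$. There are $O(n^{A+1})$ of them. Every other pair $(x,y)$ has $\chi(x)=\chi(y)$, so $x$ is related to $y$ or to $\ov y$. Hence $df^n(x)$ equals $dg^n(y)$ or its conjugate.

If both kinds of relation occur, then $g$ is intertwined with both $f$ and $\ov f$. On a special curve, one coordinate is preperiodic exactly when the other is. So the composite of the two correspondences has infinitely many preperiodic points. By Theorem \ref{gny}, $f$ is intertwined with $\ov f$. \qed

\subsection{Proof of Theorem \ref{counter}}
The construction is in the spirit of Sunada's method \cite{Sunada}. Write $S(\phi)$ for the multiset of multipliers at the fixed points of a map $\phi$, counted with multiplicity.

Let $\kappa$ be purely imaginary with $|\kappa|$ large, and put
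$$Q(w)=\frac{3w^3+11\kappa w^2+13w+5\kappa}{5\kappa w^3+13w^2+11\kappa w+3},\qquad\phi(z)=z\,Q(z^4).$$
As $\kappa\to\infty$, the zeros of the numerator tend to $\pm i\sqrt{5/11}$ and $\infty$. Those of the denominator are their reciprocals. So $\phi$ has degree $13$.

We have $Q(1/w)=1/Q(w)$, $\ov Q(-w)=-Q(w)$, $Q(1)=1$ and $Q'(1)=-1/4$. With the involution $\tau(z)=e^{i\pi/4}\,\ov z$, it follows that
$$\phi(iz)=i\phi(z),\quad\phi(1/z)=1/\phi(z),\quad\tau\circ\phi\circ\tau=-\phi,$$
and that $1$ and $-1$ are superattracting fixed points of $\phi$. Let $\pi(z)=z+1/z$. Define $f$ by $f\circ\pi=\pi\circ\phi$, and put $g=-f$. These are odd maps of degree $13$.

\smallskip
\emph{The length spectra agree.}
For even $n$ we have $g^n=f^n$. Let $n$ be odd and put $\Phi=\phi^n$, so that $g^n\circ\pi=\pi\circ(-\Phi)$.

A point $\pi(z)\neq\pm2$ is fixed by $f^n$ exactly when $z$ and $1/z$ are both fixed by $\Phi$, or both fixed by $1/\Phi$. In either case $\pi$ is a local conjugacy. The points $\pm2$ are superattracting fixed points of $f^n$, and $\pm1$ are superattracting fixed points of both $\Phi$ and $1/\Phi$. The same reasoning applies to $g^n$, except that $g^n$ exchanges $\pm2$, while $-\Phi$ and $-1/\Phi$ exchange $\pm1$. Adding multisets, we get
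$$2S(f^n)=S(\Phi)+S(1/\Phi),\qquad2S(g^n)=S(-\Phi)+S(-1/\Phi).$$
Now $-\Phi=\tau\circ\Phi\circ\tau$, and $z\mapsto iz$ conjugates $1/\Phi$ to $-1/\Phi$. Hence
\begin{equation}\label{mixed}
2S(g^n)=\ov{S(\Phi)}+S(1/\Phi).
\end{equation}
So $f$ and $g$ have the same length spectrum.

\smallskip
\emph{The multiplier spectra differ.}
By \eqref{mixed} with $n=1$, it suffices to show that neither $S(\phi)$ nor $S(1/\phi)$ is invariant under complex conjugation. As $\kappa\to\infty$, the map $Q$ tends, locally uniformly on $\C^*$, to
$$Q_\infty(w)=\frac{11w^2+5}{w(5w^2+11)}.$$

The fixed points $0$ and $\infty$ of $\phi$ have multiplier $5\kappa/3$. The other fixed points satisfy $Q(w)=1$ with $w=z^4$. These $w$ tend to the roots of $(w-1)(5w^2-6w+5)$, so the corresponding multipliers stay bounded. Thus $S(\phi)$ contains $5\kappa/3$ but not its conjugate.

The fixed points of $1/\phi$ satisfy $yQ(y^2)=1$ with $y=z^2$, that is,
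$$3y^7-5\kappa y^6+11\kappa y^5-13y^4+13y^3-11\kappa y^2+5\kappa y-3=0.$$
Their multipliers are $-1-4wQ'(w)/Q(w)$, where $w=y^2$. One root is $y=3/(5\kappa)+O(\kappa^{-2})$, and its reciprocal is another. Both give the non-real multiplier
$$\rho=-1+\frac{132}{25\kappa}+O(\kappa^{-2}).$$
The other five roots tend to $1$ and to the solutions of $5v^2-6v-16=0$, where $v=y+1/y$. Their multipliers tend to
$$-1-4\,\frac{46-55X}{146+55X},\qquad X=y^4+y^{-4}.$$
For $y=1$ this equals $0$. For the other four limits, $v=(3\pm\sqrt{89})/5$ and $X+2=36(16v+21)/125$. So $X$ is irrational, and the limit is finite and different from $-1$. Thus $S(1/\phi)$ contains $\rho$ but not $\ov\rho$.

Finally, $f$ has a superattracting fixed point, so it is not a Latt\`es map. Its multiplier $5\kappa/3$ at $\infty$ is not real, so it is not conjugate to $z^{\pm13}$ or $\pm T_{13}$. Since $g^2=f^2$, the map $g$ is also non-exceptional. \qed

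\end{document}
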